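\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}

\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}

\begin{document}

\title{Concave sequences and the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume spectrum of a closed Riemannian manifold is Gromov's non-linear
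analogue of the Laplace spectrum. We study which sequences are volume spectra.
On every closed connected manifold of dimension $n\ge3$ we show that, up to a
factor depending only on $n$, they are exactly the concave sequences that obey
the Weyl law. We also prove an analogue of Colin de Verdi\`ere's theorem on
prescribing eigenvalues: every finite, strictly increasing, strictly concave
sequence is exactly the initial segment of the volume spectrum of a metric of
any given volume. Finally, we prove universal inequalities between the widths
and show that they determine the set of triples $(\om_1,\om_2,\om_3)$ up to its
boundary.
\end{abstract}

\maketitle

\section{Introduction}

Min-max theory attaches two non-decreasing sequences to a closed connected
Riemannian manifold $(M,g)$ of dimension $n$. The \emph{Laplace spectrum} comes
from the Rayleigh quotient on the projective space of functions on $M$. The
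\emph{volume spectrum}
\[
0<\om_1(M,g)\le\om_2(M,g)\le\cdots
\]
comes from the area functional on the space of mod $2$ hypersurfaces, which by
the work of Almgren \cite{Almgren} also has the weak homotopy type of
$\RP^\infty$. The number $\om_p$ is called the \emph{$p$-width}. It was
introduced by Gromov \cite{Gromov}, and Gromov and Guth \cite{Guth} showed that
it grows like $p^{1/n}$. Liokumovich, Marques and Neves \cite{LMN} then proved
the Weyl law: there is a constant $a(n)>0$ such that
\begin{equation}\label{eq:Weyl}
\lim_{p\to\infty}p^{-1/n}\,\om_p(M,g)=a(n)\Vol(M,g)^{(n-1)/n}.
\end{equation}
The widths play a central part in the construction of minimal hypersurfaces
(e.g., \cite{MN}, \cite{Song}).

A basic question about any geometric spectrum is which sequences can occur. For
the Laplacian, Colin de Verdi\`ere \cite{CdV} showed that on a closed connected
manifold of dimension at least $3$ finitely many eigenvalues can be chosen
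freely, and Lohkamp \cite{Lohkamp} showed that the volume can be prescribed at
the same time. For the shortest lengths in finitely many free homotopy classes,
de Smit, Gornet and Sutton \cite{DGS} found necessary and sufficient conditions
in the same dimensions.

Much less is known about the volume spectrum, which has been computed in very
few cases. Chodosh and Mantoulidis \cite{CM} proved that
$\om_p=2\pi\lfloor\sqrt p\rfloor$ for the unit $2$-sphere, and Chen and Gaspar
\cite{CG} computed some low widths of products of spheres and of Berger
spheres. Song \cite{Song} showed that the widths of a manifold with cylindrical
ends grow linearly. The inverse problem has been studied from the side of
uniqueness by Ambrozio, Marques and Neves \cite{AMN} and by Marx-Kuo \cite{MK}.
We know of no description in the literature of the sequences that occur.

In this paper we show that the governing property is \emph{concavity}. Every
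volume spectrum lies within a factor $3$ of a concave sequence. Conversely, in
dimension $n\ge3$ every concave sequence with the growth \eqref{eq:Weyl} lies
within a factor $C_n$ of a volume spectrum, simultaneously for all $p$. For
finitely many widths the error can be removed altogether.

For example, for each $k$ the $3$-sphere carries a metric of volume $1$ with
$\om_p=\log(p+1)$ for $p=1,\dots,k$. It also carries one whose first three
widths are $10,15,24$, although this triple is not concave. No closed manifold
has first three widths $10,15,26$.

Our exact results do not cover all sequences. For $k\ge4$ we do not determine
the set of all $k$-tuples $(\om_1,\dots,\om_k)$, and we make no attempt to find
the best constant $C_n$.

\section{Main results and overview}\label{Sec:Results}

In this section we state the results and indicate where they are proved.
Throughout, manifolds are closed and connected, and metrics are smooth. The
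definition of the widths is recalled in Section~\ref{Sec:VolSpec}.

\begin{dfn}
A finite or infinite sequence $a_1,a_2,\dots$ of positive numbers is
\emph{concave} if, with $a_0=0$, the increments $a_p-a_{p-1}$ are non-negative
and non-increasing. An infinite sequence has \emph{Weyl growth} in dimension
$n$ if $p^{-1/n}a_p$ has a finite positive limit.
\end{dfn}

Our first theorem classifies volume spectra up to a uniform factor.

\begin{thm}\label{thm:Coarse}
For each $n\ge3$ there is a constant $C_n$ such that the following hold for
every manifold $M$ of dimension $n$.
\begin{enumerate}
\item For every metric $g$ on $M$ there is a concave sequence $(a_p)$ of Weyl
growth with $\om_p(M,g)\le a_p\le3\,\om_p(M,g)$ for all $p\ge1$.
\item For every concave sequence $(a_p)$ of Weyl growth there is a metric $g$
on $M$ with $C_n^{-1}a_p\le\om_p(M,g)\le C_na_p$ for all $p\ge1$.
\end{enumerate}
\end{thm}

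The content of the theorem is that the constants depend neither on the sequence
nor on $M$. In particular, the entire volume spectrum of any $n$-manifold can be
reproduced on any other $n$-manifold up to a factor $3C_n$.

Part (1) rests on the following inequalities, which we prove in
Section~\ref{Sec:Inequalities}.

\begin{thm}\label{thm:Inequalities}
On every Riemannian manifold of dimension at least $2$ we have
\[
\om_{p+q}\le\om_p+\om_q
\]
whenever the binomial coefficient $\binom{p+q}{p}$ is odd, and also whenever
$p=q$ is a power of $2$.
\end{thm}

We turn to exact prescription.

\begin{dfn}\label{dfn:Admissible}
A sequence $a_1,\dots,a_k$ is \emph{admissible} if there are real numbers
$t\ge0$ and $c_1>c_2>\dots>c_k>0$ such that
\begin{equation}\label{eq:Admissible}
a_p=c_1+\dots+c_p+t\lceil p/2\rceil\qquad(p=1,\dots,k).
\end{equation}
\end{dfn}

\noindent
Taking $t=0$ we see that every sequence with positive, strictly decreasing
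increments is admissible.

\begin{thm}\label{thm:Exact}
Let $M$ be a manifold of dimension at least $3$, let $V>0$, and let
$a_1,\dots,a_k$ be admissible. Then there is a metric $g$ on $M$ of volume $V$
such that $\om_p(M,g)=a_p$ for $p=1,\dots,k$.
\end{thm}

For the first three widths, Theorems~\ref{thm:Inequalities} and~\ref{thm:Exact}
match.

\begin{cor}\label{cor:Three}
Let $M$ be a manifold of dimension at least $3$ and let $V>0$. The first three
widths $a_1,a_2,a_3$ of any metric on $M$ satisfy
\[
a_1\le a_2\le2a_1,\qquad a_2\le a_3\le a_1+a_2.
\]
Conversely, every triple for which these four inequalities are strict consists
of the first three widths of a metric on $M$ of volume $V$.
\end{cor}

The geometric part of the paper is Section~\ref{Sec:Metrics}. There we start
with a quadratic function $F$ on a cube $[-1,1]^m$, and we construct a metric on
$M$ whose low widths are controlled by min-max values of $F$. The metric is
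concentrated on a thickened dense graph. This is where we need dimension at
least $3$, as the edges must be disjoint. Metrics modelled on complete graphs go
back to Colin de Verdi\`ere \cite{CdV}, the metric is prescribed on disjoint
tubes in \cite{DGS}, and Papasoglu and Swenson \cite{PS} used thickened
expanders to make spheres that are hard to cut. What we need in addition is an
asymptotically sharp estimate, from both sides, for several widths at once.

In Section~\ref{Sec:Prescribed} we choose $F$ and deduce
Theorems~\ref{thm:Coarse} and~\ref{thm:Exact} and Corollary~\ref{cor:Three}. The
remaining small error in Theorem~\ref{thm:Exact} is removed by a topological
perturbation argument, in the spirit of \cite{CdV}.

\section{The volume spectrum of a Riemannian manifold}\label{Sec:VolSpec}

In this section we fix terminology and collect standard tools. We refer to
\cite{MN} and \cite{MN2} for sweepouts, and to \cite{AFP} for sets of finite
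perimeter.

Let $(M,g)$ have dimension $n\ge2$. Let $\mC$ be the space of sets of finite
perimeter in $M$, modulo null sets, with the $L^1$ topology. We write $P_g(E)$
for the perimeter of $E$, and $P_g(E;B)$ for the part of it that lies in a Borel
set $B$. Let $\mZ$ be the space of mod $2$ boundaries $\partial E$, with the
flat topology. The mass of $\partial E$ is $P_g(E)$, and
$\partial E+\partial E'=\partial(E\triangle E')$. The map
$\partial\colon\mC\to\mZ$ is a double cover with deck transformation
$E\mapsto M-E$, and its class $\lambda$ generates $H^1(\mZ;\Z_2)$; see
\cite[Sec.~5]{MN2}.

\begin{dfn}
A \emph{$p$-sweepout} is a continuous map $\Phi\colon X\to\mZ$ from a finite
simplicial complex such that $\Phi^*\lambda^p\ne0$ and such that $\Phi$ has
\emph{no concentration of mass}. The latter means that the mass of $\Phi(x)$ in
a ball of radius $r$ tends to $0$ with $r$, uniformly in $x$ and in the ball.
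The \emph{$p$-width} $\om_p(M,g)$ is the infimum, over all $p$-sweepouts $\Phi$,
of the supremum of the masses of the cycles $\Phi(x)$.
\end{dfn}

The class of $p$-sweepouts does not depend on $g$. If $\mu^{-2}g\le g'\le\mu^2g$,
then masses for $g$ and $g'$ differ by a factor of at most $\mu^{n-1}$. Hence
$\om_p$ is a continuous function of the metric.

All of our lower bounds come from the following form of the Borsuk--Ulam
theorem, which is the method of Gromov and Guth \cite{Gromov, Guth}.

\begin{lem}\label{lem:BU}
If $\psi\colon\mC\to\R^p$ is continuous and $\psi(M-E)=-\psi(E)$ for all $E$,
then $\om_p(M,g)\ge\inf\{P_g(E):\psi(E)=0\}$.
\end{lem}

\begin{proof}
Let $\Phi\colon X\to\mZ$ be a $p$-sweepout and let $\widetilde X\to X$ be the
induced double cover. If $\psi$ had no zero on the sets lying over $\Phi(X)$,
then $\psi/|\psi|$ would give an equivariant map $\widetilde X\to S^{p-1}$. The
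class $\Phi^*\lambda$ would be pulled back from $\RP^{p-1}$, and its $p$-th
power would vanish.
\end{proof}

For upper bounds we use \emph{odd $p$-families}. These are continuous maps
$s\mapsto E_s$ from $S^p$ to $\mC$ with $E_{-s}=M-E_s$, whose boundaries have no
concentration of mass. Such a family defines a map $\RP^p\to\mZ$ that pulls
$\lambda$ back to the generator, so
\begin{equation}\label{eq:Upper}
\om_p(M,g)\le\sup_{s\in S^p}P_g(E_s).
\end{equation}
The same definition makes sense in a compact region with piecewise smooth
boundary, where we count only the perimeter in the interior. If $M$ is divided
into finitely many such regions, then odd $p$-families in the regions combine to
an odd $p$-family in $M$. Its perimeter is the sum of the interior perimeters
and of the perimeter lying on the boundaries of the regions.

\begin{lem}[cf.~\cite{Gromov, Guth}]\label{lem:Poly}
A Euclidean $n$-cube of side $r$ has an odd $p$-family with perimeters at most
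$n\,p^{1/n}r^{n-1}$. A closed manifold $(M,g)$ has an odd $p$-family with
perimeters at most $C(M,g)\,p^{1/n}$.
\end{lem}

\begin{proof}
Let $q\ne0$ be a polynomial of degree at most $d$ in each variable. It changes
sign at most $d$ times on each line parallel to an axis. By slicing, the set
$\{q>0\}$ has perimeter at most $nd\,r^{n-1}$ in any open cube of side $r$ with
edges parallel to the axes. In particular, families of such sets with $d$
bounded have no concentration of mass.

For $d=\lfloor p^{1/n}\rfloor$ these polynomials, together with $0$, form a
space of dimension $(d+1)^n\ge p+1$. Let $q$ range over the unit sphere of a
subspace of dimension $p+1$. The zero set of each $q$ is null, so $\{q>0\}$
depends continuously on $q$, and we obtain the first family. For the second,
triangulate $M$, identify each $n$-simplex with a simplex in the unit cube by a
bi-Lipschitz map, and use the first family in each of them.
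\end{proof}

Lastly, let $Q$ be an open Euclidean cube of side $r$ and let $E$ have finite
perimeter $P$ in $Q$. Let $u$ be $1$ on $E$ and $-1$ off $E$, and let
$\si\in\{\pm1\}$ be a value that $u$ takes on at least half of $Q$. By the
relative isoperimetric inequality and the trace theorem \cite[Ch.~3]{AFP}, and
by scaling, there is a constant $K$ depending only on $n$ such that
\begin{equation}\label{eq:Cube}
\int_Q|u-\si|\le KrP,\qquad\int_{\partial Q}|u-\si|\le KP.
\end{equation}
In the second integral $u$ denotes the trace from inside $Q$.

\section{Inequalities between the widths}\label{Sec:Inequalities}

The purpose of this section is to prove Theorem~\ref{thm:Inequalities} and part
(1) of Theorem~\ref{thm:Coarse}. We build new sweepouts by adding cycles, an
operation that is also used in \cite{Guth}. The count in the second half of the
proof is the classical computation of divided powers in the homology of
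$\RP^\infty$. All homology and cohomology is taken with coefficients in $\Z_2$.

\begin{proof}[Proof of Theorem~\ref{thm:Inequalities}]
Suppose first that $\binom{p+q}p$ is odd. Let $\Phi\colon X\to\mZ$ be a
$p$-sweepout and $\Psi\colon Y\to\mZ$ a $q$-sweepout, and put
$\alpha=\Phi^*\lambda$ and $\beta=\Psi^*\lambda$. The map
$(x,y)\mapsto\Phi(x)+\Psi(y)$ is continuous and has no concentration of mass. It
pulls $\lambda$ back to $\alpha\otimes1+1\otimes\beta$, because the symmetric
difference of two sets is replaced by its complement when either one of the sets
is. The $(p+q)$-th power of this class has the component
$\binom{p+q}p\alpha^p\otimes\beta^q\ne0$ in $H^p(X)\otimes H^q(Y)$. So the map
is a $(p+q)$-sweepout. As mass is subadditive, the inequality follows.

Now let $p$ be a power of $2$ and let $\Phi$ be a $p$-sweepout. By Thom's
theorem \cite{Thom}, every mod $2$ homology class of a finite complex is the
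image of the fundamental class of a closed smooth manifold. After composing
$\Phi$ with a suitable map, we may therefore assume that its domain is a closed
$p$-manifold $B$ and that $\langle\Phi^*\lambda^p,[B]\rangle=1$.

Let $Y$ be the space of unordered pairs $\{x,y\}$ of points of $B$, let
$\Delta\subset Y$ be the diagonal, and let $Y'$ be obtained by attaching to $Y$
the cone over $\Delta$. This is a finite complex. Since $Y-\Delta$ is a manifold
of dimension $2p$, there is a fundamental class
$[Y']\in H_{2p}(Y')=H_{2p}(Y,\Delta)$. The map
$\Theta\{x,y\}=\Phi(x)+\Phi(y)$ vanishes on $\Delta$, and we extend it by $0$
over the cone. It is enough to show that
$\langle\Theta^*\lambda^{2p},[Y']\rangle=1$.

Let $\widetilde B=\{(x,E):\partial E=\Phi(x)\}$. Odd functions on this double
cover are the sections of a line bundle on $B$ with first Stiefel--Whitney class
$\Phi^*\lambda$. Choose smooth sections $f_1,\dots,f_{2p}$ in general position.
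Then no $p+1$ of them have a common zero. Moreover, for each
$J\subset\{1,\dots,2p\}$ with $\#J=p$, the common zeros of the $f_j$ with
$j\in J$ are transverse and form a set $Z_J$ of odd cardinality.

The formula
\[
h_j\bigl(\{x,y\},E\triangle E'\bigr)=f_j(x,E)\,f_j(y,E')
\]
defines an odd function on the double cover of $Y$ induced by $\Theta$. So $h_j$
is a section of a line bundle with class $\Theta^*\lambda$. Over $\Delta$, on
the sheet given by the empty set, the vector $h=(h_1,\dots,h_{2p})$ has entries
$f_j(x,E)^2$. These are non-negative and not all zero. Hence $h$ extends over the
cone without zeros, by linear interpolation to $(1,\dots,1)$.

At any point of $B$ at most $p$ of the $f_j$ vanish. So the zeros of $h$ are the
pairs $\{x,y\}$ with $x\in Z_J$ and $y\in Z_{J^c}$ for some $J$. At such a pair
$f_j(y)\ne0$ for $j\in J$, and $f_j(x)\ne0$ for $j\in J^c$, so the zero is
transverse. It follows that
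\[
\langle\Theta^*\lambda^{2p},[Y']\rangle
\equiv\sum_{\{J,J^c\}}\#Z_J\cdot\#Z_{J^c}
\equiv\frac12\binom{2p}p\pmod2.
\]
The exponent of $2$ in $\binom{2p}p$ is the number of ones in the binary
expansion of $p$. This is $1$, so the right hand side is odd.
\end{proof}

\begin{cor}\label{cor:Multiples}
If $d$ is a power of $2$, then $\om_{jd}\le j\,\om_d$ for all $j\ge1$.
\end{cor}

\begin{proof}
When $j$ is a power of $2$, apply the second case of
Theorem~\ref{thm:Inequalities} repeatedly. In general, write $j$ as a sum of
distinct powers of $2$ and apply the first case, recalling that $\binom{p+q}p$ is
odd when the binary expansions of $p$ and $q$ have no one in common.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coarse}\,(1)]
Put $\om_0=0$. Given $p\ge1$, let $d$ be the power of $2$ with $d\le p<2d$. For
all $q\ge0$ we have
\[
\om_q\le\lceil q/d\rceil\,\om_d\le(1+2q/p)\,\om_p.
\]
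The right hand side is an affine function of $q$ that takes the value $3\om_p$
at $q=p$. Hence the least concave majorant $(a_q)_{q\ge0}$ of $(\om_q)_{q\ge0}$
exists and satisfies $\om_p\le a_p\le3\om_p$. It has $a_0=0$, and it is
non-decreasing because it is concave and non-negative.

Let $L$ be the limit in \eqref{eq:Weyl}. For each $\eps>0$ there is a constant
$C$ such that the concave function $C+(L+\eps)q^{1/n}$ bounds $\om_q$ for all
$q$. It then bounds $a_q$ as well. So $q^{-1/n}a_q\to L$.
\end{proof}

\section{Constructing metrics from a quadratic function}\label{Sec:Metrics}

For an integer $m\ge1$ and $\Lambda>0$, let $\mW(m,\Lambda)$ be the set of
symmetric $m\times m$ matrices with entries in $[0,\Lambda]$. For such a matrix
$W$ we write $|W|=\sum_{i,j}W_{ij}$ and
\[
F_W(x)=\sum_{i,j=1}^mW_{ij}(1-x_ix_j),\qquad x\in[-1,1]^m.
\]
Note that
\begin{equation}\label{eq:Lipschitz}
0\le F_W\le2|W|,\qquad|F_W(x)-F_W(y)|\le2|W|\max_i|x_i-y_i|.
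\end{equation}

The whole of this section is devoted to the following result. The parameters
$\nu$ and $A$ describe $\nu$ auxiliary cubes with faces of area $A$. They will
serve to produce the Weyl growth in Theorem~\ref{thm:Coarse} and to adjust the
volume in Theorem~\ref{thm:Exact}.

\begin{prop}\label{prop:Metric}
Let $M$ be a manifold of dimension $n\ge3$. Fix integers $m,k,\nu\ge1$ and real
numbers $\Lambda,A,\eps>0$. There are metrics $g_W$ on $M$, depending
continuously on $W\in\mW(m,\Lambda)$, whose widths $\om_p=\om_p(M,g_W)$ and
volumes have the following properties.
\begin{enumerate}
\item If $\psi\colon[-1,1]^m\to\R^p$ is continuous and odd, then
\[
\om_p\ge\min\{F_W(x):\psi(x)=0\}-\eps.
\]
\item If $p\le k$ and $\gamma\colon S^p\to[-1,1]^m$ is continuous and odd, then
\[
\om_p\le\max_{s\in S^p}F_W(\gamma(s))+2pA+\eps.
\]
\item For all $p\ge1$ we have
$\om_p\le2|W|+\bigl(\eps+n4^{n-1}A\nu^{1-1/n}\bigr)p^{1/n}$.
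\item For all $j\ge1$ we have $\om_{\nu j^n}\ge\nu Aj/K$.
\item $\Vol(M,g_W)\le\eps+2^n\nu A^{n/(n-1)}$.
\end{enumerate}
Moreover, if $V$ exceeds the bound in $(5)$, then there is a continuous family of
metrics of volume $V$ with properties $(1)$ and $(2)$.
\end{prop}

\begin{proof}
Let $N$ be a large integer. The symbols $O(\cdot)$ and $o(1)$ refer to
$N\to\infty$. They may depend on $n,m,k$ and $\Lambda$, but they are uniform in
$W$, $\psi$ and $\gamma$.

\medskip\noindent
{\bf The graph.} Consider the complete graph with vertices $v=(i,l)$, where
$1\le i\le m$ and $1\le l\le N$. We call $i$ the \emph{layer} of $v$. To an edge
$e$ that joins the layers $i$ and $j$, which may be equal, we give the weight
\[
w_e=4W_{ij}N^{-2}+N^{-3}.
\]
For a choice of signs $\si=(\si_v)$, let $\cut(\si)$ be the total weight of the
edges whose ends have different signs. Let $y(\si)\in[-1,1]^m$ be the vector of
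the averages of $\si$ over the layers. Summing $W_{ij}N^{-2}(1-\si_v\si_{v'})$
over all ordered pairs of vertices gives $F_W(y(\si))$. Therefore
\begin{equation}\label{eq:Cut}
F_W(y(\si))\le\cut(\si)\le F_W(y(\si))+m^2/N.
\end{equation}
Similarly, $\sum_ew_e\le2|W|+m^2/N$.

\medskip\noindent
{\bf The thickened graph.} Put $\beta=1/(2n)$, and define
\[
\eta=N^{\beta-1},\qquad r=\eta^{1/(n-1)},\qquad b=N^{\beta/2-2},\qquad
\theta_e=w_e/b.
\]
These scales are chosen so that
\begin{equation}\label{eq:Scales}
\max_e\theta_e=o(1),\qquad Nb/\eta=o(1),\qquad\frac1{N\eta}=o(1),\qquad
N^{1-1/n}\eta=o(1).
\end{equation}
For each vertex $v$ take a copy $Q_v$ of the cube $[0,r]^n$. By
\eqref{eq:Scales}, for large $N$ we can choose pairwise disjoint closed balls
$D_{v,e}\subset(0,r)^{n-1}$ of area $b$, one for each edge $e$ at $v$. Let
$\delta>0$ be small, let $D^+_{v,e}$ be the concentric ball whose radius is
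larger by $\delta$, and put
\[
U_v=[-\delta,r+\delta]^n\ \cup\ \bigcup_{e\ni v}D^+_{v,e}\times[r,2r]
\ \subset\ \R^n.
\]
The last coordinate will be called the \emph{height}. We also take $\nu$
auxiliary cubes $[0,r']^n$, where $r'=A^{1/(n-1)}$, and enlarge each of them to
$[-\delta,r'+\delta]^n$. We choose $\delta<\min(r,r')/2$ so small that:
\begin{itemize}
\item for each $v$ the balls $D^+_{v,e}$ are disjoint, lie in $(0,r)^{n-1}$, and
have area at most $(1+1/N)b$;
\item each horizontal slice of $U_v$ has area at most $2\eta$;
\item each horizontal slice of an enlarged auxiliary cube has area at most $2A$.
\end{itemize}

For each edge $e=\{v,v'\}$, glue $D^+_{v,e}\times\{2r\}$ to
$D^+_{v',e}\times\{2r\}$ by an isometry, and call the resulting disc $\Sigma_e$.
We choose the isometries so that the result is orientable. The cylinders
$D_{v,e}\times[r,2r]$ and $D_{v',e}\times[r,2r]$ join to form a closed straight
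tube $T_e$ from $Q_v$ to $Q_{v'}$. Let $U$ be the flat manifold, with piecewise
smooth boundary, formed by the glued sets $U_v$ and the enlarged auxiliary cubes.

The space $U$ is an orientable union of cubes and $1$-handles. Place the cubes in
a coordinate ball of $M$. Since $n\ge3$, the cores of the handles can be routed
through this ball as disjoint embedded arcs, and by thickening the arcs we embed
$U$ in $M$. We do this for a slightly larger $\delta$ and use a partition of
unity. This gives a metric $g_0$ on $M$ that restricts to the flat metric on $U$.
Let $U_0$ be the closure of $M-U$.

\medskip\noindent
{\bf The metrics.} The cubes $Q_v$, the tubes $T_e$ and the auxiliary cubes form
a compact subset of the interior of $U$. Given $\rho_0\in(0,1)$, choose a smooth
function $\rho\colon M\to[\rho_0,1]$ that is $1$ on this subset and $\rho_0$ on
$U_0$. Choose smooth functions $\chi_e\colon M\to[0,1]$ with $\chi_e=1$ on
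$\Sigma_e$. We take their supports to be pairwise disjoint, and disjoint from all
the cubes and from the tubes other than $T_e$. Now set
\[
g_W=\rho^2\Bigl(1-\sum_e(1-\theta_e)\chi_e\Bigr)^{2/(n-1)}g_0.
\]
Only the numbers $\theta_e\in(0,1)$ depend on $W$, so this is a continuous family
of metrics. We have $g_W\le g_0$ everywhere, with equality on each $Q_v$ and on
each auxiliary cube. On $T_e$, areas for $g_W$ are at least $\theta_e$ times
areas for $g_0$. The disc $\Sigma_e$ has $g_W$-area at most $(1+1/N)w_e$.

In all upper bounds we use on $U_0$ the restriction of the family that
Lemma~\ref{lem:Poly} provides for $(M,g_0)$. Whatever the sets are in the rest of
$M$, the perimeter lying in $U_0$, including its boundary, is then at most
$\rho_0^{n-1}C'p^{1/n}$. Here $C'$ depends only on $g_0$ and $U$. We choose
$\rho_0$ last, so small that
\begin{equation}\label{eq:Outside}
\rho_0^{n-1}C'\le1/N,\qquad\rho_0^n\Vol(M,g_0)\le1/N.
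\end{equation}

\medskip\noindent
{\bf Property (1).} Let $E\in\mC$, and let $u$ be $1$ on $E$ and $-1$ off $E$.
Let $u_v$ be the average of $u$ over $Q_v$, and let $x(E)\in[-1,1]^m$ be the
vector of the averages of the $u_v$ over the layers. The map $E\mapsto x(E)$ is
continuous, and $x(M-E)=-x(E)$. We claim that
\begin{equation}\label{eq:Lower}
F_W(x(E))\le(1+o(1))\,P_{g_W}(E),
\end{equation}
uniformly in $E$.

Let $P_v$ be the $g_0$-perimeter of $E$ in the interior of $Q_v$, and let
$P_e=P_{g_0}(E;T_e)$. These sets are pairwise disjoint, so
\[
P_{g_W}(E)\ge\sum_vP_v+\sum_e\theta_eP_e.
\]
Let $\si_v$ be a value that $u$ takes on at least half of $Q_v$. Let $B_{v,e}$ be
the integral of $|u-\si_v|$ over $D_{v,e}\times\{r\}$, where the trace is taken
from inside $Q_v$. By \eqref{eq:Cube} we have $\sum_eB_{v,e}\le KP_v$.

Let $e=\{v,v'\}$, and slice by the lines parallel to the axis of $T_e$. The
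$L^1$ distance between the two traces at the ends of the tube is at most the
total variation of $u$ on the closed tube, which is $2P_e$. Hence
\[
b\,|\si_v-\si_{v'}|\le2P_e+B_{v,e}+B_{v',e}.
\]
We multiply by $\theta_e/2$ and sum over $e$. For large $N$ this gives
\[
\cut(\si)\le\sum_e\theta_eP_e+\frac K2\bigl(\max_e\theta_e\bigr)\sum_vP_v
\le P_{g_W}(E).
\]
By \eqref{eq:Cube} we also have $|u_v-\si_v|\le KP_v/\eta$. Thus each coordinate
of $x(E)-y(\si)$ is at most $KP_{g_W}(E)/(N\eta)$ in absolute value. The claim
now follows from \eqref{eq:Lipschitz}, \eqref{eq:Cut} and \eqref{eq:Scales}.

Apply Lemma~\ref{lem:BU} to $E\mapsto\psi(x(E))$. Since $F_W\le2m^2\Lambda$,
inequality \eqref{eq:Lower} gives (1) for large $N$.

\medskip\noindent
{\bf Property (2).} For $s=(s_0,\dots,s_p)\in S^p$, consider the non-constant
polynomial $q_s(z)=\sum_{j=0}^ps_jz^{j+1}$. For each layer $i$, choose a real
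number $\tau$ such that the set
\[
I_i(s)=\{z\in[0,N]:q_s(z)>\tau\}
\]
has measure $N(1+\gamma_i(s))/2$. The level sets of $q_s$ are finite. So such a
$\tau$ exists, and $I_i(s)$ is unique up to a null set. Uniqueness shows that
$I_i(-s)$ is the complement of $I_i(s)$. It also shows that $I_i(s)$ is
$L^1$-continuous in $s$: along a convergent sequence of parameters we may take
the $\tau$ bounded and pass to a convergent subsequence.

For $v=(i,l)$, let $f_v\colon U_v\to[l-1,l]$ be the height, rescaled affinely,
and put
\[
E_s\cap U_v=f_v^{-1}(I_i(s)).
\]
Similarly, rescale the height on the $l$-th enlarged auxiliary cube to a function
$f$ with values in $[l-1,l]$, and let $E_s$ be the set $\{\sum_{j=0}^ps_jf^j>0\}$
there. Together with the family on $U_0$, this defines an odd $p$-family in $M$.
There is no concentration of mass, because the boundaries inside $U$ consist of
parts of the discs $\Sigma_e$ and a bounded number of horizontal slices.

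Fix $s$. Call $v=(i,l)$ \emph{mixed} if $q_s-\tau$ has a root in $(l-1,l)$, where
$\tau$ is the number chosen for the layer $i$. Each layer has at most $p+1$ mixed
vertices. If $v$ is not mixed, then up to a null set $E_s$ either contains $U_v$
or misses it, and we put $\si_v=1$ or $\si_v=-1$ accordingly. For mixed $v$ we put
$\si_v=1$. Then $|y_i(\si)-\gamma_i(s)|\le2(p+1)/N$ for all $i$. The perimeter
of $E_s$ has four parts.
\begin{itemize}
\item Inside the sets $U_v$ there are at most $m(p+1)$ slices. Their total area
is at most $2m(p+1)\eta=o(1)$.
\item A disc $\Sigma_e$ carries perimeter only if $e$ has a mixed end or ends of
different signs. The edges with a mixed end have total weight $O(1/N)$. So the
discs contribute at most $(1+1/N)\cut(\si)+o(1)$.
\item Inside the enlarged auxiliary cubes there are at most $p$ slices, of total
area at most $2pA$.
\item The set $U_0$ contributes $o(1)$, by \eqref{eq:Outside}.
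\end{itemize}
With \eqref{eq:Lipschitz} and \eqref{eq:Cut} we obtain
$P_{g_W}(E_s)\le F_W(\gamma(s))+2pA+o(1)$, and (2) follows from \eqref{eq:Upper}.

\medskip\noindent
{\bf Property (3).} Each $U_v$ fits in a cube of side $3r$. So all of them can be
placed in a Euclidean cube of side
$3r\lceil(mN)^{1/n}\rceil\le6r(mN)^{1/n}$, with disjoint interiors. Restrict to
them the family that Lemma~\ref{lem:Poly} gives in this cube. Since $g_W\le g_0$,
the total perimeter inside the sets $U_v$ is at most
\[
n\,6^{n-1}(mN)^{1-1/n}\eta\,p^{1/n}=o(1)\,p^{1/n}.
\]
In the same way, place the enlarged auxiliary cubes in a cube of side at most
$4r'\nu^{1/n}$. They contribute at most $n4^{n-1}A\nu^{1-1/n}p^{1/n}$. The discs
$\Sigma_e$ have total area at most $2|W|+o(1)$, and $U_0$ contributes at most
$p^{1/n}/N$. The terms $o(1)$ do not depend on $p$, so (3) follows from
\eqref{eq:Upper}.

\medskip\noindent
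{\bf Properties (4) and (5).} Divide each auxiliary cube into $j^n$ equal cubes.
Apply Lemma~\ref{lem:BU} to the $\nu j^n$ averages of $u$ over these small cubes.
A set that bisects a small cube has perimeter at least $Aj^{1-n}/K$ inside it, by
\eqref{eq:Cube}. This gives (4).

The sets $U_v$ have total volume at most $mN(3r)^n$, which is $o(1)$ by the last
relation in \eqref{eq:Scales}. Each enlarged auxiliary cube has volume at most
$(2r')^n$. Together with \eqref{eq:Outside} this gives (5).

\medskip\noindent
{\bf The volume.} Let $h$ be the height on the first auxiliary cube, and let
$\chi\ne0$ be a smooth function supported in its interior. Consider the metrics
$g_W+\mu\chi^2dh^2$ for $\mu\ge0$. Their volume increases strictly and
continuously to infinity with $\mu$. So it equals $V$ for a unique $\mu$, which
depends continuously on $W$. Property (1) persists because the metric has
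increased. Property (2) persists because, on the support of $\chi$, the
boundaries used in its proof are horizontal slices, and their areas do not depend
on $\mu$.
\end{proof}

\section{Metrics with prescribed widths}\label{Sec:Prescribed}

In this last section we apply Proposition~\ref{prop:Metric} to one explicit
quadratic function. Fix integers $k\ge1$ and $R\ge3$, and put $m=kR$. We regard
the indices $1,\dots,m$ as arranged on a circle, so that $x_{m+1}=x_1$. We divide
them into $k$ consecutive blocks of length $R$, and we write $\bar x_i$ for the
average of $x$ over the $i$-th block. For $t\ge0$ and $c_1\ge\dots\ge c_k\ge0$,
put
\begin{equation}\label{eq:Model}
F(x)=\sum_{i=1}^kc_i(1-\bar x_i^2)+\frac t4\sum_{j=1}^m(1-x_jx_{j+1}).
\end{equation}
This is $F_W$ for a symmetric matrix $W$ with non-negative entries that depends
linearly on $(c,t)$. Indeed, each entry whose two indices lie in the $i$-th block
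receives $c_i/R^2$, and each entry whose indices are cyclically adjacent receives
a further $t/8$. When $t=0$ we have $|W|=c_1+\dots+c_k$.

\begin{lem}\label{lem:Model}
Let $1\le p\le k$ and $a_p=c_1+\dots+c_p+t\lceil p/2\rceil$.
\begin{enumerate}
\item[$(i)$] If $\bar x_1=\dots=\bar x_p=0$, then $F(x)\ge a_p-tk^22^{1-R}$.
\item[$(ii)$] There is a continuous odd map $\gamma\colon S^p\to[-1,1]^m$ with
$F\circ\gamma\le a_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_m$ be independent random signs with means $x_1,\dots,x_m$.
Let $S$ be the number of $j$ with $\xi_j\ne\xi_{j+1}$, counted around the circle.
Then $S$ is always even, and the second term of \eqref{eq:Model} equals
$\frac t2\,\mathbb E(S)$.

For $(i)$, the first term is at least $c_1+\dots+c_p$. If $\bar x_i=0$, then by
the inequality of the arithmetic and geometric means the probability that all
signs in the $i$-th block are $1$ is at most $2^{-R}$. The same holds for $-1$.
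So with probability at least $1-p\,2^{1-R}$, each of the first $p$ blocks
contains a change of sign. In that case $S\ge p$, and hence
$S\ge2\lceil p/2\rceil$. This proves $(i)$.

For $(ii)$, put $q_s(z)=\sum_{l=0}^ps_lz^l$ for $s\in S^p$, and define
\[
\gamma_j(s)=\int_{j-1}^j\sgn q_s(z)\,dz.
\]
This map is continuous and odd. Let $x=\gamma(s)$. As $q_s$ has at most $p$
roots, we have $\bar x_i=\pm1$ for all but at most $p$ blocks. So the first term
of \eqref{eq:Model} is at most $c_1+\dots+c_p$. For the second term we may take
$\xi_j=\sgn q_s(z_j)$, where the $z_j\in(j-1,j)$ are independent and uniformly
distributed. The sequence $\xi_1,\dots,\xi_m$ changes sign at most $p$ times.
Thus $S\le p+1$, and since $S$ is even, $S\le2\lceil p/2\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Exact}]
Let $a=(a_1,\dots,a_k)$ be given by \eqref{eq:Admissible}, and keep $t$ fixed. The
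map $c\mapsto a$ is an affine isomorphism of $\R^k$, and the conditions on $c$
are open. So there is an $\eps\in(0,V/2)$ such that every point $a'$ of the cube
\[
B=a+[-2\eps,2\eps]^k
\]
is admissible with the same $t$. Choose $R\ge3$ with $tk^22^{1-R}\le\eps$. For
$a'\in B$, let $W(a')$ be the matrix of the corresponding function
\eqref{eq:Model}. It depends continuously on $a'$ and lies in $\mW(m,\Lambda)$
for some fixed $\Lambda$.

Apply Proposition~\ref{prop:Metric} with $\nu=1$ and with $A$ so small that
$2kA\le\eps$ and $2^nA^{n/(n-1)}<V/2$. We obtain a continuous family of metrics
$g_{W(a')}$ of volume $V$ with properties (1) and (2). Let $\Omega(a')\in\R^k$ be
the vector of the first $k$ widths of $g_{W(a')}$. The map $\Omega$ is
continuous. We use (1) with $\psi(x)=(\bar x_1,\dots,\bar x_p)$ and (2) with the
map $\gamma$ of Lemma~\ref{lem:Model}, and we find
\[
|\Omega_p(a')-a'_p|\le2\eps\qquad(a'\in B,\ p=1,\dots,k).
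\]
Hence $a'\mapsto a+a'-\Omega(a')$ maps $B$ into itself. By Brouwer's theorem it
has a fixed point $a'$, and there $\Omega(a')=a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Three}]
The inequalities follow from the monotonicity of the widths and from
Theorem~\ref{thm:Inequalities} with $(p,q)=(1,1)$ and $(p,q)=(1,2)$.

Suppose that they are strict. Then the increments $d_1=a_1$, $d_2=a_2-a_1$ and
$d_3=a_3-a_2$ satisfy $0<d_2<d_1$ and $0<d_3<d_1$. So we can choose $t$ with
\[
\max(0,d_3-d_2)<t<\min(d_1-d_2,d_3).
\]
Now \eqref{eq:Admissible} holds with $c_1=d_1-t$, $c_2=d_2$ and $c_3=d_3-t$, and
$c_1>c_2>c_3>0$. Thus the triple is admissible, and Theorem~\ref{thm:Exact}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Coarse}\,(2)]
Since $(a_p)$ has Weyl growth, we can choose $k$ such that
\begin{equation}\label{eq:Tail}
\tfrac12a_p\le a_k(p/k)^{1/n}\le2a_p\qquad\text{for all }p\ge k.
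\end{equation}
Let $W$ be the matrix of \eqref{eq:Model} with $R=3$, $t=0$ and
$c_i=a_i-a_{i-1}$. Then $|W|=a_k$. Let $g$ be the metric $g_W$ that
Proposition~\ref{prop:Metric} gives for
\[
\nu=k,\qquad A=a_k/k,\qquad\eps=\min\bigl(a_1/2,\;a_kk^{-1/n}\bigr).
\]

Suppose that $p\le k$. By concavity $pA\le a_p$. So properties (1) and (2),
together with Lemma~\ref{lem:Model}, give
\[
\tfrac12a_p\le a_p-\eps\le\om_p(M,g)\le a_p+2pA+\eps\le4a_p.
\]

Suppose that $p\ge k$. By property (3) and \eqref{eq:Tail},
\[
\om_p(M,g)\le(3+n4^{n-1})\,a_k(p/k)^{1/n}\le2(3+n4^{n-1})\,a_p.
\]
Let $j=\lfloor(p/k)^{1/n}\rfloor$, so that $kj^n\le p$ and
$j\ge\frac12(p/k)^{1/n}$. By property (4) and \eqref{eq:Tail},
\[
\om_p(M,g)\ge\om_{kj^n}(M,g)\ge\frac{a_kj}K\ge\frac{a_p}{4K}.
\]
The theorem follows with $C_n=\max\bigl(4K,\;2(3+n4^{n-1})\bigr)$.
\end{proof}

\begin{rem}
The constant $3$ in Theorem~\ref{thm:Coarse}\,(1) cannot be replaced by a number
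below $3/2$. Indeed, Corollary~\ref{cor:Three} provides metrics whose first three
widths are arbitrarily close to $1,1,2$, and a concave sequence that bounds
$1,1,2$ from above has $a_2\ge3/2$. Theorem~\ref{thm:Exact} also shows that the
bound $\om_p\le p\,\om_1$ of Corollary~\ref{cor:Multiples} is sharp: for $p\ge2$
the ratio $\om_p/\om_1$ takes every value in $(1,p)$ on every manifold of
dimension at least $3$.
\end{rem}

\begin{rem}
We do not know whether $\om_{p+q}\le\om_p+\om_q$ holds for all $p$ and $q$. The
first pair not covered by Theorem~\ref{thm:Inequalities} is $(p,q)=(1,3)$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Almgren}
F.~J. Almgren, \emph{The homotopy groups of the integral cycle groups}, Topology
\textbf{1} (1962), 257--299.

\bibitem{AFP}
L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and
free discontinuity problems}, Oxford University Press, 2000.

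\bibitem{AMN}
L.~Ambrozio, F.~C. Marques and A.~Neves, \emph{Rigidity theorems for the area
widths of Riemannian manifolds}, preprint, 2024.

\bibitem{CG}
J.~Chen and P.~Gaspar, \emph{Volume spectrum of fiber bundles and the widths of
Berger spheres}, arXiv:2505.09548.

\bibitem{CM}
O.~Chodosh and C.~Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{137} (2023), 245--342.

\bibitem{CdV}
Y.~Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie
du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987),
599--615.

\bibitem{DGS}
B.~de Smit, R.~Gornet and C.~J. Sutton, \emph{Sunada's method and the covering
spectrum}, J. Differential Geom. \textbf{86} (2010), 501--537.

\bibitem{Gromov}
M.~Gromov, \emph{Dimension, non-linear spectra and width}, Geometric aspects of
functional analysis (1986/87), Lecture Notes in Math. \textbf{1317}, Springer,
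1988, 132--184.

\bibitem{Guth}
L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares},
Geom. Funct. Anal. \textbf{18} (2009), 1917--1987.

\bibitem{LMN}
Y.~Liokumovich, F.~C. Marques and A.~Neves, \emph{Weyl law for the volume
spectrum}, Ann. of Math. (2) \textbf{187} (2018), 933--961.

\bibitem{Lohkamp}
J.~Lohkamp, \emph{Discontinuity of geometric expansions}, Comment. Math. Helv.
\textbf{71} (1996), 213--228.

\bibitem{MN}
F.~C. Marques and A.~Neves, \emph{Existence of infinitely many minimal
hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017),
577--616.

\bibitem{MN2}
F.~C. Marques and A.~Neves, \emph{Morse index of multiplicity one min-max minimal
hypersurfaces and topology}, Adv. Math. \textbf{378} (2021), 107527.

\bibitem{MK}
J.~Marx-Kuo, \emph{The isospectral problem for $p$-widths: an application of Zoll
metrics}, preprint, 2024.

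\bibitem{PS}
P.~Papasoglu and E.~Swenson, \emph{A sphere hard to cut}, preprint, 2015.

\bibitem{Song}
A.~Song, \emph{Existence of infinitely many minimal hypersurfaces in closed
manifolds}, Ann. of Math. (2) \textbf{197} (2023), 859--895.

\bibitem{Thom}
R.~Thom, \emph{Quelques propri\'et\'es globales des vari\'et\'es
diff\'erentiables}, Comment. Math. Helv. \textbf{28} (1954), 17--86.

\end{thebibliography}

\end{document}
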